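\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\ch}{\mathrm{ch}}
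\newcommand{\ind}{\mathrm{ind}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

\begin{document}

\title[Jordan decomposition of blocks of disconnected groups]
{Jordan decomposition of blocks for disconnected reductive groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C33, 20C20, 20G40}
\maketitle

\begin{abstract}
Let $G$ be the group of rational points of a possibly disconnected reductive group over a finite field of characteristic $p$, and let $\ell\neq p$ be a prime. We prove that the sum of the $\ell$-blocks of $G$ with a given semisimple parameter is Morita equivalent, over an $\ell$-adic ring, to a sum of essentially unipotent blocks of an explicit endoscopic group. There is no condition on $p$, on $\ell$, on the centre or on the component group.

The components may also act by field automorphisms and exceptional isogenies. Thus the result applies to every finite group with a normal quasi-simple subgroup of simply connected Lie type. The equivalence is canonical relative to a pinning, and it commutes with Harish-Chandra induction.
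\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\mc G^\circ$ be a connected reductive group over $\overline{\F}_p$, and let $G^\circ$ be the finite group of fixed points of a Steinberg endomorphism. We work over the ring of integers $\cO$ of a large enough finite extension of $\Q_\ell$, where $\ell\neq p$.

The irreducible characters of $G^\circ$ fall into rational series, labelled by the semisimple classes of the dual finite group. Lusztig's Jordan decomposition matches the series of $s$ with the unipotent characters of the centralizer of $s$ \cite{DeLu,Lus1,Lus2}. Brou\'e and Michel \cite{BrMi} showed that the series whose labels have a fixed $\ell'$-part $s$ form a union of $\ell$-blocks. This gives a central idempotent $e_s\in\cO G^\circ$, and the problem, which goes back to Brou\'e \cite{Bro}, is to lift the Jordan decomposition to a Morita equivalence for $\cO G^\circ e_s$. The work of Bonnaf\'e, Dat and Rouquier \cite{BoRo,BDR} reduces to isolated $s$, and Ruhstorfer \cite{Ruh} made such reductions compatible with certain groups of automorphisms. These equivalences come from Levi subgroups, so they leave the isolated series untouched.

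Lusztig and Yun \cite{LuYu} treated all $s$ at once, by comparing Hecke categories of $\mc G^\circ$ and of an endoscopic group. Their theorem concerns connected groups and $\overline{\Q}_\ell$-coefficients, and it has been extended in two separate directions. Solleveld \cite[Theorems C and D]{Sol} allowed disconnected groups, still over $\overline{\Q}_\ell$. See \cite{ArMi,Mis} for related results on ordinary characters when $p\geq5$. Eteve \cite{Ete3} constructed a categorical Jordan decomposition with modular coefficients for connected groups.\\

Our aim is a theorem that goes in both directions, for a wider class of groups than the algebraic ones. This is not a formal consequence of the connected case. One has to know how the components act on the equivalence, including the resulting cocycles, and $\ell$ may divide the order of the component group.

Let $\mc G$ be any group that contains $\mc G^\circ$ as a normal subgroup and acts on it by bijective endomorphisms, their inverses and products of these. Suppose that $\epsilon\in\mc G$ acts as a Steinberg endomorphism. We put
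\[
G=Z_{\mc G}(\epsilon),\qquad G^\circ=G\cap\mc G^\circ,\qquad \bar G=G/\langle\epsilon\rangle .
\]
The group of rational points of any smooth $\F_q$-group scheme with reductive neutral component is of the form $\bar G$. So are extensions of $G^\circ$ by field and graph automorphisms, see Example \ref{ex:groups}. Let $\Rep_s(G)$ be the category of $\cO G$-modules on which the sum $e_s^G$ of the $G$-conjugates of $e_s$ acts as the identity.

In Paragraph \ref{par:endo} we attach to $s$ a pair $(\mc H,\sigma)$ of the same kind as $(\mc G,\epsilon)$. The group $\mc H^\circ$ is dual to the connected centralizer of $s$. The finite group $H^\circ$ has a distinguished linear character $\hat\chi$, and $\Rep_\chi(H)$ consists of the $\cO H$-modules that lie over the unipotent blocks of $H^\circ$ twisted by $\hat\chi$. Following \cite{Sol}, we call these essentially unipotent.

\begin{thmintro}\label{thm:A} \textup{(see Theorem \ref{thm:main})}\\
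For every semisimple $\ell'$-element $s$ there is an $\cO$-linear equivalence of abelian categories
\[
J:\Rep_s(G)\longrightarrow\Rep_\chi(H).
\]
It carries the action of $\epsilon$ to the action of $\sigma$, so it restricts to an equivalence $\Rep_s(\bar G)\cong\Rep_\chi(\bar H)$. It is canonical once we fix pinnings, an additive character of $\F_p$ and a parameter representing $s$.
\end{thmintro}

\begin{thmintro}\label{thm:B} \textup{(see Theorem \ref{thm:ind})}\\
The equivalence $J$ commutes with Harish-Chandra induction from possibly disconnected Levi subgroups, and with induction from subgroups of $G$ that contain $G^\circ$ and $\epsilon$. It matches Deligne--Lusztig characters, with the usual signs.
\end{thmintro}

We record three special cases.

\begin{thmintro}\label{thm:C} \textup{(see Corollary \ref{cor:cases})}
\enuma{
\item Let $\mathbf G$ be a smooth $\F_q$-group scheme with reductive neutral component. Then $\Rep_s(\mathbf G(\F_q))\cong\Rep_\chi(\mathbf H(\F_q))$ over $\cO$, for an endoscopic group $\mathbf H$ of the same kind.
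\item Suppose that $\mc G=\mc G^\circ\rtimes A$, where $A$ contains $\epsilon$ and preserves a pinning. Then $\Rep_s(G)$ is equivalent to the category of modules of a semidirect product $H^\circ\rtimes\Omega$ that lie over the unipotent blocks of $H^\circ$. No cocycle occurs.
\item Let $\mc G^\circ$ be simple and simply connected, with $G^\circ$ quasi-simple. Every $\ell$-block of every finite group with normal subgroup $G^\circ$ is Morita equivalent to an essentially unipotent block of an endoscopic group $\bar H$.
}
\end{thmintro}

For $\ell\nmid|G^\circ|$, part (a) gives a Jordan decomposition in characteristic zero for every rational series, as in \cite[Theorem D]{Sol}. Our endoscopic group has the same neutral component and the same rational components as the one in \cite{Sol}. However, it is glued by means of a pinning rather than the normalizer of a torus, and we do not compare the two groups over $\cO$. We also do not treat Lusztig induction from arbitrary Levi subgroups, and we do not prove that $J$ is splendid or independent of $\ell$. For connected groups without outer automorphisms we claim no novelty, in view of \cite{Ete3}.\\

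We prove Theorem \ref{thm:A} by describing the projective $\cO G$-modules, and all maps between them, in terms of a monoidal category of Soergel bimodules. This strategy is that of \cite{LuYu} and \cite{Ete3}. For connected groups, the description of tilting sheaves by bimodules is in \cite{BeYu,BeRi,Gou,DLYZ}. The projectivity of their traces is due to Eteve \cite{Ete2} and Zhu \cite{Zhu}, and the computation of the categorical trace is in \cite{Ete1,Zhu,GRV}, following ideas of \cite{BZN}. We need these results for the groups $\mc G$, with control of all components, so we prove them in full.

The new ingredient is the graded ring $S$ of Section \ref{sec:SB}. It records how the centre of $\mc G^\circ$ is glued to the components of $\mc G$. With $S$, the categories attached to $\mc G$ and to $\mc H$ consist of the same bimodules, so there are no cocycles left to compare.

\section{Modular series and endoscopic groups}

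We identify algebraic groups with their $\overline{\F}_p$-points. All varieties are replaced by their perfections, which does not change \'etale sheaves. An \emph{automorphism} of a connected reductive group means an element of the group generated by its bijective endomorphisms. It is an automorphism of the perfection.

Fix a pinning of $\mc G^\circ$. So we have a Borel subgroup $\mc B=\mc T\mc U$, roots $\Phi\supset\Phi^+\supset\Pi$, a Weyl group $W$, and for $\alpha\in\Pi$ a homomorphism $SL_2\to\mc G^\circ$ with root homomorphisms $u_{\pm\alpha}$. An automorphism is \emph{pinned} if it stabilizes $\mc T$ and sends each $u_\alpha(x)$, $\alpha\in\Pi$, to $u_{\alpha'}(x^{p^i})$, with $\alpha'\in\Pi$ and $i\in\Z$ depending on $\alpha$. Every automorphism is the product of an inner and a pinned one. By the isogeny theorem \cite[\S 9.6]{Spr}, an automorphism of $\mc T$ that permutes the simple roots and coroots compatibly, up to powers of $p$, extends uniquely to a pinned automorphism.

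\begin{cond}\label{cond}
$\mc G$ is a group with normal subgroup $\mc G^\circ$, on which it acts by automorphisms. The subgroup $A\subset\mc G$ acts by pinned automorphisms and satisfies $\mc G=\mc G^\circ A$. The element $\epsilon\in A$ acts as a Steinberg endomorphism.
\end{cond}

The presence of $A$ is no restriction. By Lang's theorem all elements of $\mc G^\circ\epsilon$ are $\mc G^\circ$-conjugate, so $\epsilon$ preserves some pinning, and we may take for $A$ the group of all elements that preserve it. We put $Z=A\cap\mc G^\circ$, a central subgroup of $\mc G^\circ$, and we define $G,G^\circ,\bar G$ as in the introduction.

We regard $\mc G$ as the disjoint union of the cosets of $\mc G^\circ$, its \emph{components}. By Lang's theorem, a component meets $G$ if and only if it commutes with $\mc G^\circ\epsilon$ in $\mc G/\mc G^\circ$.

\begin{ex}\label{ex:groups}
(a) Let $\mathbf G$ be a smooth $\F_q$-group scheme with reductive neutral component. Take $\mc G=\mathbf G(\overline{\F}_p)\rtimes\langle\epsilon\rangle$, with $\epsilon$ acting as the Frobenius map. Then $\bar G=\mathbf G(\F_q)$.

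(b) Let $\mc G^\circ$ be simple and simply connected, with a Steinberg endomorphism $F$ whose fixed point group $G^\circ$ is quasi-simple. Let $C$ be the centralizer of $F$ in the automorphism group of $\mc G^\circ$. Then $\mr{Aut}(G^\circ)=C/\langle F\rangle$ \cite[\S 2.5]{GLS}. For any group $\Gamma$ with normal subgroup $G^\circ$, put
\[
G=\Gamma\times_{\mr{Aut}(G^\circ)}C,\qquad \mc G=(\mc G^\circ\rtimes G)/G^\circ,\qquad \epsilon=(1,F)\in G,
\]
with $G^\circ$ embedded antidiagonally. Then $Z_{\mc G}(\epsilon)=G$ and $\bar G=\Gamma$.
\end{ex}

\subsection{Series of blocks} \

The group $\tilde W=W\rtimes A$ acts on $\mc T$. It permutes the root subgroups, and hence the set $\Phi$. Its normal subgroup $Z$ acts trivially, and $\tilde W/Z=N_{\mc G}(\mc T)/\mc T$. For $w\in\tilde W$ we write $l(w)$ for the length of its $W$-part, and $\dot w\in N_{\mc G}(\mc T)$ for a representative.

Let $\tilde{\mc T}$ be the inverse limit of $\mc T$ along the $m$-th power maps with $p\nmid m$. The kernel $\pi$ of $\tilde{\mc T}\to\mc T$ is the tame fundamental group of $\mc T$. For $w\in W\epsilon$, the Lang covering $\lambda_w(t)=t^{-1}w(t)$ identifies the finite group $\mc T^w$ with $\pi/(w-1)\pi$. We fix the sign of this identification in Paragraph \ref{par:ch}. The variety
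\[
Y(w)=\{g\,\mc U\in\mc G^\circ/\mc U : g^{-1}\epsilon g\in\mc U\dot w\,\mc U\}
\]
is smooth of dimension $l(w)$. Its cohomology gives the Deligne--Lusztig characters $R_w(\theta)$ of $G^\circ$, for the characters $\theta$ of $\mc T^w$.

Fix an integer $n$, prime to $p\ell$, that kills the $\ell'$-part of every $\mc T^w$. We assume that $\cO$ contains the roots of unity of order $pn$. Let $\K$ be its fraction field and $\kappa$ its residue field. For a character $\chi:\pi/n\pi\to\cO^\times$, put
\[
\Phi_\chi=\{\alpha\in\Phi:\chi\circ\alpha^\vee=1\},\qquad\Phi_\chi^+=\Phi_\chi\cap\Phi^+ .
\]
Let $\Pi_\chi$ and $W_\chi$ be the basis and the Weyl group of this root system.

A \emph{parameter} is a pair $(\chi,w)$ with $w\in W\epsilon$ and $w\chi=\chi$. We use the following standard facts, see \cite[\S 5]{DeLu}, \cite[\S 1.2]{Sol}, \cite{BrMi} and \cite[\S 9]{BoRo}.
\begin{itemize}
\item Every parameter determines a conjugacy class of semisimple $\ell'$-elements $s$ in the dual finite group, and all these classes occur.
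\item Two parameters give the same class if and only if the pairs $(\chi,W_\chi w)$ are $W$-conjugate.
\item There is a central idempotent $e_s\in\cO G^\circ$ whose irreducible characters are the constituents of the $R_w(\theta)$ such that $(\theta_{\ell'},w)$ belongs to $s$. These idempotents are orthogonal, with sum $1$.
\end{itemize}
This defines $e_s^G$ and $\Rep_s(G)$ as in the introduction. We regard $\Rep_s(\bar G)$ as the subcategory where $\epsilon$ acts trivially.

\subsection{The endoscopic group} \label{par:endo} \

Fix a parameter $(\chi,w)$ for $s$. Let $\mc H^\circ$ be a pinned connected reductive group with maximal torus $\mc T$, roots $\Phi_\chi$ and simple roots $\Pi_\chi$. The group
\[
A_\chi=\{v\in\tilde W: v\chi=\chi,\ v\Phi_\chi^+=\Phi_\chi^+\}
\]
acts on $\mc H^\circ$ by pinned automorphisms. It contains $Z$, which is also a central subgroup of $\mc H^\circ$. As $W$ fixes $Z\subset\mc T$ pointwise, the antidiagonal copy of $Z$ is normal in $\mc H^\circ\rtimes A_\chi$. We define
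\begin{equation}\label{eq:H}
\mc H=(\mc H^\circ\rtimes A_\chi)/Z .
\end{equation}
Let $\sigma$ be the unique element of $W_\chi w\cap A_\chi$. It acts on $\mc T$ as an endomorphism, a power of which is $t\mapsto t^{p^i}$ with $i>0$. Hence it acts on $\mc H^\circ$ as a Steinberg endomorphism. So $(\mc H,A_\chi,\sigma)$ satisfies Condition \ref{cond}, with the same $\mc T$, $Z$ and $n$, and we get groups $H,H^\circ,\bar H$.

The pair $(\chi,\sigma)$ is also a parameter for $\mc H$, and its semisimple element is central. Therefore $\chi$ extends uniquely from $\mc T^\sigma$ to a linear character $\hat\chi$ of $H^\circ$ of order prime to $p$. The idempotent of $(\chi,\sigma)$ is the twist by $\hat\chi$ of the unipotent idempotent. It is $H$-invariant, and it defines $\Rep_\chi(H)$.

\section{Graded Soergel bimodules}\label{sec:SB}

Let $\pi_\ell$ be the pro-$\ell$ part of $\pi$. We put
\[
R=\cO[[\pi_\ell\times\pi/n\pi]],\qquad S=R\otimes_{\cO[\pi]}\cO[\tilde Z],
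\]
where $\tilde Z$ is the preimage of $Z$ in $\tilde{\mc T}$. The characters $\chi$ of $\pi/n\pi$ give idempotents $e_\chi\in R$, and each $Re_\chi\cong\cO[[\pi_\ell]]$ is a local domain. The commutative ring $S$ is graded by $Z$. Its part of degree $1$ is $R$, and its part of degree $z$ is free over $R$ on any lift of $z$. The group $\tilde W$ acts on $S$.

Fix a topological generator $\zeta$ of the tame fundamental group of $\mathbb G_m$, and put $x_\alpha=\alpha^\vee(\zeta)-1\in R$. This element is not a zero divisor, and $x_\alpha e_\chi$ is a unit of $Re_\chi$ if $\alpha\notin\Phi_\chi$. The group $\tilde W$ permutes the ideals $x_\alpha S$ as it permutes the roots. For $y\in\tilde Z$ we have $s_\alpha(y)=y\,\alpha^\vee(\alpha(y))^{-1}$, with $\alpha(y)$ in the tame fundamental group of $\mathbb G_m$. Hence
\begin{equation}\label{eq:cong}
s_\alpha(f)\equiv f \bmod x_\alpha\qquad\text{for all } f\in S.
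\end{equation}

We consider $A$-graded $S$-bimodules on which $\cO$ acts centrally. Morphisms preserve degrees, and the monoidal product is $\otimes_S$. A bimodule \emph{has degree} $a$ if it is supported on the coset $aZ$.

For $w\in\tilde W$ let $Q_w=S\mathbf e_w$, where $\mathbf e_wf=w(f)\mathbf e_w$ and the degree of $\mathbf e_w$ is the $A$-part of $w$. Then $Q_v\otimes Q_w\cong Q_{vw}$, and $Q_w$ depends up to isomorphism only on $wZ$. Since $W$ acts faithfully on $\pi_\ell$,
\begin{equation}\label{eq:HomQ}
\End(Q_w)=R,\qquad\Hom(Q_v,Q_w)=0\quad\text{if }vZ\neq wZ .
\end{equation}
For any root $\alpha$, by \eqref{eq:cong} we have a bimodule
\[
B_\alpha=\{(f\mathbf e_1,g\,\mathbf e_{s_\alpha})\in Q_1\oplus Q_{s_\alpha}: f\equiv g\bmod x_\alpha\}.
\]
It is an extension of $Q_1$ by $Q_{s_\alpha}$, and
\begin{equation}\label{eq:B}
Q_w\otimes B_\alpha\cong B_{w\alpha}\otimes Q_w,\qquad
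B_\alpha e_\chi=Q_1e_\chi\oplus Q_{s_\alpha}e_\chi\quad\text{if }\alpha\notin\Phi_\chi .
\end{equation}
Let $\SB(\mc G)$ be the smallest full subcategory that contains the $B_\alpha$ with $\alpha\in\Pi$ and the $Q_a$ with $a\in A$, and is closed under $\otimes$, finite direct sums and direct summands. Let $\SB(\mc G)_\chi$ consist of its objects with $M=e_\chi Me_\chi$. This is a monoidal category with unit $Se_\chi$.

\begin{lem}\label{lem:rigid}
The categories $\SB(\mc G)$ and $\SB(\mc G)_\chi$ are rigid.
\end{lem}
\begin{proof}
The $Q_a$ are invertible, so it suffices to see that $B_\alpha$ is self-dual on both sides. Regard $B_\alpha$ as a subring of $S\times S$, where $S$ acts from the left via $f\mapsto(f,f)$ and from the right via $f\mapsto(f,s_\alpha f)$. It has the left basis $(1,1),(x_\alpha,0)$. In this basis, the trace form associated with $(f,g)\mapsto(f-g)/x_\alpha$ has the invertible Gram matrix $\left(\begin{smallmatrix}0&1\\1&x_\alpha\end{smallmatrix}\right)$. So the dual for the left structure is $B_\alpha$ with its two actions exchanged. The ring automorphism $(f,g)\mapsto(f,s_\alpha g)$ exchanges these actions. Hence both duals are isomorphic to $B_\alpha$.
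\end{proof}

The category $\SB(\mc H)$ consists of $A_\chi$-graded bimodules over the same ring $S$. We can coarsen their gradings along the projection $A_\chi\to A$. The combinatorics in the next proof is that of the minimal elements in \cite[\S 4]{LuYu}.

\begin{prop}\label{prop:endo}
Coarsening the grading is a monoidal equivalence $\SB(\mc H)_\chi\to\SB(\mc G)_\chi$.
\end{prop}
\begin{proof}
An object of $\SB(\mc H)_\chi$ of degree $a\in A_\chi$ is a summand of a bimodule filtered by $Q_we_\chi$ with $w\in W_\chi a$. The sets $W_\chi aZ$ for distinct cosets $aZ$ are disjoint. So by \eqref{eq:HomQ} there are no morphisms between objects of different degrees, even after coarsening. On a single coset $aZ$ the map $A_\chi\to A$ is injective. Hence coarsening is fully faithful. It is clearly monoidal, and it remains to find its essential image.

Call $w\in\tilde W$ \emph{$\chi$-minimal} if $w\Phi_\chi^+\subset\Phi^+$. Then $Q_we_\chi\in\SB(\mc G)$, by induction on $l(w)$ for all $\chi$ at once. Indeed, if $l(w)>0$, pick $\alpha\in\Pi$ with $w\alpha<0$. Then $\alpha\notin\Phi_\chi$, so $Q_{s_\alpha}e_\chi\in\SB(\mc G)$ by \eqref{eq:B}, and $ws_\alpha$ is shorter and $s_\alpha\chi$-minimal.

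Likewise $B_\beta e_\chi\in\SB(\mc G)$ for $\beta\in\Pi_\chi$, by induction on the height of $\beta$. If $\beta\notin\Pi$, pick $\alpha\in\Pi$ with $\langle\beta,\alpha^\vee\rangle>0$. Then $\alpha\notin\Phi_\chi$, for otherwise $\alpha$ and $\beta$ would be distinct elements of $\Pi_\chi$. So $s_\alpha\beta\in\Pi_{s_\alpha\chi}$ has smaller height, and $B_\beta e_\chi\cong Q_{s_\alpha}\otimes B_{s_\alpha\beta}\otimes Q_{s_\alpha}e_\chi$. Thus $\SB(\mc H)_\chi$ maps into $\SB(\mc G)_\chi$.

Conversely, consider the finite direct sums of bimodules $Q_w\otimes M$ with $w$ $\chi$-minimal and $M\in\SB(\mc H)_\chi$. This class contains $Se_\chi$ and is stable under $Q_a\otimes-$ for $a\in A$. It is also stable under $B_\alpha\otimes-$ for $\alpha\in\Pi$, by \eqref{eq:B}:
\begin{itemize}
\item if $\alpha\notin\Phi_{w\chi}$, we get $(Q_w\oplus Q_{s_\alpha w})\otimes M$, and $s_\alpha w$ is $\chi$-minimal;
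\item if $\alpha\in\Phi_{w\chi}$, we get $Q_w\otimes B_{w^{-1}\alpha}\otimes M$, and $w^{-1}\alpha\in\Pi_\chi$.
\end{itemize}
So every object of $\SB(\mc G)_\chi$ is a summand of an object in this class. Multiplication by $e_\chi$ from the left retains only the terms with $w\chi=\chi$, that is, with $w\in A_\chi$. These lie in $\SB(\mc H)_\chi$.
\end{proof}

\section{Monodromic sheaves}

For a variety or quotient stack $X$, let $D(X)$ be the bounded derived category of \'etale sheaves of $\cO$-modules with torsion cohomology sheaves. On $\mc G$ and its quotients we require support on finitely many components. Torsion sheaves are filtered unions of constructible ones, so the base change theorems, the K\"unneth formula and Artin vanishing apply. We only push forward along representable maps.

The unit for $\otimes=\otimes^L_{\cO}$ is $\E=(\K/\cO)[-1]$. On complexes of torsion modules, the completion $\widehat M=R\Hom_{\cO}(\E,M)$ is a fully faithful functor, with $\widehat M\otimes\E\cong M$ and $\widehat M\otimes\kappa\cong M\otimes\kappa$.

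The convolution of $X\in D(\mc G/\mc U)$ and $Y\in D(\mc U\backslash\mc G/\mc U)$ is defined with the $!$-pushforward along $\mc G\times^{\mc U}\mc G\to\mc G$. Thus
\[
(X*Y)_x=R\Gamma_c\big(\mc G/\mc U,\ y\mapsto X_y\otimes Y_{y^{-1}x}\big).
\]
The objects of $D(\mc U\backslash\mc G/\mc U)$ supported on $\mc B$ form a copy of $D(\mc T)$. We write $\delta_g$ for the sheaf $\E$ on $\mc Ug\,\mc U$, extended by zero.

\subsection{Tilting sheaves} \

Let $r=\dim\mc T$. A discrete $R$-module $M$ gives a sheaf $\underline M$ on $\mc T$, whose cohomology is that of $\pi$. Poincar\'e duality for $\mc T$ and for $\pi_\ell\cong\Z_\ell^r$ gives $R\Gamma_c(\mc T,\underline M)\cong R\Gamma(\mc T,\underline M)[-r]$, naturally in $M$.

Let $R^\vee$ be the module of locally constant functions $\pi_\ell\times\pi/n\pi\to\K/\cO$, and put $\one=\underline{R^\vee}[r-1]$. Since $R^\vee$ is coinduced, we obtain
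\begin{equation}\label{eq:torus}
R\Hom(\one,\one)=R,\qquad \one*\underline M\cong\underline M,\qquad
R\Gamma_c(\mc T,\lambda_w^*\one)\cong\E\otimes\cO[\mc T^w]
\end{equation}
for $w\in W\epsilon$. The second isomorphism is natural in $M$. In the third, $R$ acts through its quotient $R/(f-w(f):f\in R)=\cO[\mc T^w]$, and $\mc T^w$ acts by the regular representation.

For $w\in\tilde W/Z$ let $j_w$ be the inclusion of $\mc B\dot w\mc B$. Let $\mc L_w$ be the pullback of $\one$ along the map $ut\dot wu'\mapsto t$ on this cell. Put
\[
\Delta_w=j_{w!}\mc L_w[l(w)],\qquad\nabla_w=j_{w*}\mc L_w[l(w)].
\]
These are ind-versions of the free-monodromic sheaves of \cite{BeYu}, as in \cite{Zhu,DLYZ}. The next lemma applies to the $\mc L_w$ and their external products, for all torus actions by translations.

\begin{lem}\label{lem:mon}
Let $\rho:X\to X'$ be a torsor for a torus. Let $j$ denote the inclusion of a locally closed part of $X'$, and also that of its preimage. Let $\mc F$ be a sheaf on this preimage. Suppose that $\mc F$ is a filtered union of iterated extensions of $\kappa$-sheaves, each equivariant against a tame rank one local system on the torus. Then $\rho_!j_*\mc F\to j_*\rho_!\mc F$ is an isomorphism.
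\end{lem}
\begin{proof}
Both sides commute with filtered unions and extensions, and the claim is local on $X'$. So we may assume that $\rho$ is trivial and that $\mc F$ is an external product. Now apply the K\"unneth formula.
\end{proof}

Let $\Mon$ be the thick subcategory of $D(\mc U\backslash\mc G/\mc U)$ generated by the $\Delta_w$.

\begin{prop}\label{prop:mon}
\enuma{
\item $\Hom(\Delta_v,\nabla_w[i])$ is $R$ if $v=w$ and $i=0$, and is zero otherwise.
\item If $l(vw)=l(v)+l(w)$, then $\Delta_v*\Delta_w\cong\Delta_{vw}$ and $\nabla_v*\nabla_w\cong\nabla_{vw}$. Moreover $\Delta_w*\nabla_{w^{-1}}\cong\one\cong\nabla_{w^{-1}}*\Delta_w$.
\item For $\alpha\in\Pi$ there is a distinguished triangle $\Delta_{s_\alpha}\to\nabla_{s_\alpha}\to\one/x_\alpha$, where $\one/x_\alpha$ is the cone of $x_\alpha\in\End(\one)$.
\item $\Mon$ is also generated by the $\nabla_w$. It is a monoidal category with unit $\one$.
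}
\end{prop}
\begin{proof}
(a) Each stratum of $\mc U\backslash\mc G/\mc U$ is a gerbe over $\mc T$ for a connected unipotent group. Use adjunction and \eqref{eq:torus}.

(b) Multiplication factors as $\mc G\times^{\mc U}\mc G\to\mc G\times^{\mc B}\mc G\to\mc G$. The first map is a $\mc T$-torsor and the second is proper on each component. If the lengths add, the second map sends $\mc B\dot v\mc B\times^{\mc B}\mc B\dot w\mc B$ isomorphically onto $\mc B\dot v\dot w\mc B$. So the first two formulas follow from \eqref{eq:torus}, the K\"unneth formula and Lemma \ref{lem:mon}.

They reduce the last formula to a simple reflection $s$. After integration along $\mc T$, the stalks of $\Delta_s*\nabla_s$ are cohomology groups of $\mathbb P^1$. Over $\mc B\dot s\mc B$ the coefficients are unions of tame local systems on $\mathbb G_m$, extended by $!$ at $0$ and by $*$ at $\infty$. Their cohomology vanishes. Over $\mc B$ the coefficients are constant on $\mathbb A^1$ and extended by zero, which gives $\one*\one\cong\one$. The other order is symmetric.

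(c) The sheaf $\mc L_{s_\alpha}$ is tamely ramified along $\mc B$, with local monodromy $\alpha^\vee(\zeta)^{\pm1}$. So the restriction of $\nabla_{s_\alpha}$ to $\mc B$ is $\one/x_\alpha$.

(d) By (c), the pairs $\{\one,\Delta_s\}$ and $\{\one,\nabla_s\}$ generate the same thick subcategory. Together with (b), this shows that $\Mon$ is stable under $-*\Delta_s$ and $-*\nabla_s$. So it is closed under convolution and contains the $\nabla_w$, which generate it by symmetry.

By \eqref{eq:torus} and (b), the functors $\one*-$ and $-*\one$ preserve each $\Delta_w$ and $\nabla_w$, and are bijective on the groups in (a). Hence they are equivalences of $\Mon$. Together with $\one*\one\cong\one$, this says that $\one$ is a unit \cite[\S 2.1]{EGNO}.
\end{proof}

For $\alpha\in\Pi$ and $s=s_\alpha$, let $\Theta_\alpha$ be the fibre of $\nabla_s\oplus\one\to\one/x_\alpha$. It lies in distinguished triangles
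\begin{equation}\label{eq:theta}
\Delta_s\to\Theta_\alpha\to\one,\qquad\one\to\Theta_\alpha\to\nabla_s .
\end{equation}
Let $\Tilt\subset\Mon$ be generated by the $\Theta_\alpha$ and the $\Delta_a=\nabla_a$ with $a\in A$, under convolution, finite direct sums and summands. Let $\mc F(\Delta)$ be the closure of the $\Delta_w$ under extensions and summands, and define $\mc F(\nabla)$ in the same way.

Using one or the other triangle in \eqref{eq:theta}, we see that $\Delta_w*\Theta_\alpha$ is an extension of $\Delta_w$ and $\Delta_{ws}$ in some order. The same holds for $\nabla$. Therefore
\begin{equation}\label{eq:filt}
\mc F(\Delta)*\Tilt\subset\mc F(\Delta),\qquad\mc F(\nabla)*\Tilt\subset\mc F(\nabla).
\end{equation}
In particular $\Tilt\subset\mc F(\Delta)\cap\mc F(\nabla)$. By \eqref{eq:theta}, $\Tilt$ generates $\Mon$ as a thick subcategory.

\subsection{The Whittaker functor} \

Fix a nontrivial character $\psi:\F_p\to\cO^\times$, and let $\mc L_\psi$ be its Artin--Schreier sheaf on $\mathbb G_a$. Let $\mc U^-$ be the unipotent radical of the opposite Borel subgroup. We pull $\mc L_\psi$ back along the homomorphism $\mc U^-\to\mathbb G_a$ that sends $u_{-\alpha}(x)$ to $x$ for $\alpha\in\Pi$ and kills the other root subgroups. Since $\mc L_\psi$ is invariant under $x\mapsto x^p$, this pullback is invariant under all of $A$.

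The \emph{Whittaker sheaves} are the $(\mc U^-,\mc L_\psi)$-equivariant objects of $D(\mc G/\mc U)$. They form a full subcategory. It is stable under right convolution and under the left translations $\mc F\mapsto a\mc F$ with $a\in A$, and these two operations commute.

If $l(w)>0$, every point of $\mc T\dot w\,\mc U/\mc U$ is fixed by some $u_{-\alpha}(\mathbb G_a)$ with $\alpha\in\Pi$. So Whittaker sheaves vanish outside the open set $\mc U^-\mc TA\,\mc U/\mc U$, and restriction to $\mc TA$ is an equivalence from Whittaker sheaves to $D(\mc TA)$. Let $\Xi$ correspond to $\one$. For $X\in\Mon$ we put
\[
\V(X)=\bigoplus\nolimits_{a\in A}\Hom(a\Xi,\Xi*X).
\]
There are associative products $\V(X)\otimes_{\cO}\V(Y)\to\V(X*Y)$, given by $f\cdot g=(f*Y)\circ(ag)$ for $f$ of degree $a$.

Every $\underline M$ is canonically equivariant for the translation action of $\tilde{\mc T}$ on $\mc T$. This structure extends the monodromy action of $\pi$, is natural in $M$, and commutes with convolution on $\mc T$. It identifies the graded ring $\V(\one)=\bigoplus_{z\in Z}\Hom(z\one,\one)$ with $S$. Thus $\V$ is a lax monoidal functor to $A$-graded $S$-bimodules.

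\begin{thm}\label{thm:soergel}
The functor $\V$ is a monoidal equivalence $\Tilt\to\SB(\mc G)$. It sends distinguished triangles in $\mc F(\Delta)$ to short exact sequences, and $\V(\Delta_w)\cong Q_w$.
\end{thm}
\begin{proof}
\emph{Standard objects.} For $a\in A$, the restriction of $\Xi*\Delta_a$ to $\mc TA$ is $\one*\delta_a\cong a\one$. So $\Xi*\Delta_a\cong a\Xi$, and transport of structure gives $\V(\Delta_a)\cong Q_a$.

Let $s=s_\alpha$ with $\alpha\in\Pi$, and let $\dot s^{-1}$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Then $\Delta_s\cong\one*\delta_{\dot s}[1]$. For a Whittaker sheaf $\mc F$ on $\mc G^\circ/\mc U$, the stalk of $\mc F*\delta_{\dot s}$ at $t\in\mc T$ is the compactly supported cohomology of $\mc F$ on the line $\{tu_\alpha(x)\dot s^{-1}\mc U\}$. The point $x=0$ lies outside the open cell. For $x\neq0$, a computation in $SL_2$ gives
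\[
t\,u_\alpha(x)\dot s^{-1}\mc U=u_{-\alpha}(y)\,s(t)\,\alpha^\vee(y)^{-1}\mc U,\qquad y=(\alpha(t)x)^{-1}.
\]
Hence
\begin{equation}\label{eq:gamma}
(\mc F*\delta_{\dot s})|_{\mc T}\cong s^*(\mc F|_{\mc T}*\gamma),\qquad\gamma=\alpha^\vee_!(\E\otimes\mc L_\psi|_{\mathbb G_m}).
\end{equation}
This isomorphism is natural in $\mc F$. It commutes with translations by $Z$, because $\alpha$ is trivial on $Z$.

For a tame rank one local system $\mc K$, the complex $R\Gamma_c(\mathbb G_m,\mc L_\psi\otimes\mc K)$ has rank one and lies in degree $1$. So $-*\gamma[1]$ is an exact $R$-linear functor on the sheaves $\underline M$, which commutes with unions and fixes the simple ones. It is therefore the tensor product with a free $R$-module of rank one. Choose an isomorphism $\one\cong s^*(\one*\gamma[1])$. By \eqref{eq:gamma} it gives an isomorphism $\mathbf e:\Xi\to\Xi*\Delta_s$, with $f\cdot\mathbf e=\mathbf e\cdot s(f)$ for $f\in S$. Thus $\V(\Delta_s)\cong Q_s$.

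\emph{Monoidality.} By Proposition \ref{prop:mon}.b, each $\Xi*\Delta_w$ and each $\Xi*\nabla_w$ is isomorphic to some $a\Xi$. By \eqref{eq:torus}, $\Hom(a\Xi,b\,\Xi[i])=0$ for $i\neq0$. Hence $\V$ is exact on $\mc F(\Delta)$ and on $\mc F(\nabla)$, and for $X$ in either class, $\Xi*X$ is a summand of a finite sum of objects $a\Xi$. The product map
\[
\Big(\bigoplus\nolimits_a\Hom(a\Xi,\mc F)\Big)\otimes_S\V(Y)\to\bigoplus\nolimits_a\Hom(a\Xi,\mc F*Y)
\]
is bijective for $\mc F=b\,\Xi$, and therefore for $\mc F=\Xi*X$. So $\V(X)\otimes_S\V(Y)\cong\V(X*Y)$, and $\V(\Delta_w)\cong Q_w\cong\V(\nabla_w)$ for all $w$.

The triangle in Proposition \ref{prop:mon}.c gives a surjection $\V(\nabla_s)\to S/x_\alpha S$. It sends $\mathbf e_s$ to a unit of $R/x_\alpha R$. That unit lifts to a unit of $R$, so after rescaling $\mathbf e_s$ we may assume that it is $1$. The definition of $\Theta_\alpha$ now gives $\V(\Theta_\alpha)\cong B_\alpha$.

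\emph{Full faithfulness.} Consider the map $\Hom(X,Y)\to\Hom(\V X,\V Y)$. It is bijective for $X=\one$ and $Y=\nabla_w$, by Proposition \ref{prop:mon}.a and \eqref{eq:HomQ}. As functors of $Y\in\mc F(\nabla)$, the source is exact and the target is left exact. So the map is bijective for $X=\one$ and all $Y\in\mc F(\nabla)$.

Convolving with the invertible object $\nabla_{w^{-1}}$ and using \eqref{eq:filt}, we get bijectivity for $X=\Delta_w$ and $Y\in\Tilt$. The same exactness argument in the first variable extends this to all $X\in\mc F(\Delta)$. Finally, $\Tilt$ is idempotent complete, so its essential image is $\SB(\mc G)$.
\end{proof}

\section{Projective representations as traces}

\subsection{The trace functor} \label{par:ch} \

Let $c:\mc G/\mc U\to\mc U\backslash\mc G/\mc U$ be the map $g\mapsto g^{-1}\epsilon g$. For $X\in\Mon$ and a component $C$ of $\mc G$, let $\Gamma_C(X)$ be the completion of $R\Gamma_c(C/\mc U,c^*X)$. It is a complex of $\cO G^\circ$-modules. Left translation makes
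\[
\ch(X)=\bigoplus\nolimits_C H^0\Gamma_C(X)
\]
into an $\cO G$-module. We write $\Gamma=\Gamma_{\mc G^\circ}$, and we say that $X$ \emph{has degree} $\epsilon$ if it is supported on $\mc G^\circ\epsilon$. In that case only the components that meet $G$ contribute, so $\ch(X)=\ind_{G^\circ}^GH^0\Gamma(X)$.

By base change, $\ch(X*Y)$ is computed on the space of pairs $(g\,\mc U,h\,\mc U)$, with coefficients $X_{g^{-1}h}\otimes Y_{h^{-1}\epsilon g}$. The substitution $(g,h)\mapsto(h,\epsilon g)$ gives natural $G$-isomorphisms $\tau_{X,Y}:\ch(X*Y)\to\ch(Y*X)$. Composing substitutions shows that
\begin{equation}\label{eq:tau}
\tau_{X*X',Y}=\tau_{X',Y*X}\circ\tau_{X,X'*Y},\qquad\tau_{Y,X}\circ\tau_{X,Y}=\text{the action of }\epsilon .
\end{equation}
So $\ch$ is a trace functor in the sense of Appendix \ref{sec:A}.

Let $\mc Y$ be the quotient of $\mc U\backslash\mc G^\circ\epsilon/\mc U$ by the conjugation action of $\mc T$. For $X$ of degree $\epsilon$, let $X^\flat\in D(\mc Y)$ be its $!$-pushforward. The stack $\mc Y$ has one point for each $w\in W\epsilon$, whose automorphism group is an extension of $\mc T^w$ by a connected unipotent group. So the sheaves on that stratum are the complexes of torsion $\cO[\mc T^w]$-modules. By \eqref{eq:torus} and Lemma \ref{lem:mon},
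\begin{equation}\label{eq:flat}
\Delta_w^\flat\cong j_{w!}(\E\otimes\cO[\mc T^w])[l(w)],\qquad
\nabla_w^\flat\cong j_{w*}(\E\otimes\cO[\mc T^w])[l(w)].
\end{equation}
The map $\mc G^\circ/\mc B\to\mc Y$ induced by $c$ is smooth, and $\Gamma(X)$ is the completed cohomology of the pullback of $X^\flat$. Hence
\begin{equation}\label{eq:DL}
\Gamma(\Delta_w)\cong R\Gamma_c(Y(w),\cO)[l(w)],\qquad\Gamma(\nabla_w)\cong R\Gamma(Y(w),\cO)[l(w)].
\end{equation}
Here $R=\End(\one)$ acts through $\cO[\mc T^w]$. We normalize the identification $\pi/(w-1)\pi\cong\mc T^w$ so that this is the usual action. The normalization involves only $\mc T$ and $w$.

For connected groups, the next result is due to Eteve \cite{Ete2} and Zhu \cite{Zhu}.

\begin{prop}\label{prop:proj}
If $K\in\Tilt$ has degree $\epsilon$, then $\Gamma(K)$ is a finitely generated projective $\cO G^\circ$-module, placed in degree $0$.
\end{prop}
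\begin{proof}
Let $w_0\in W$ be the longest element, $N=l(w_0)$ and $w\in W\epsilon$. Proposition \ref{prop:mon}.b gives
\[
\Delta_w\cong\Delta_{w_0}*\nabla_{w_0w}\cong\delta_{\dot w_0}*\nabla_{w_0w}[N].
\]
The pairs $(g\,\mc U,h\,\mc U)$ in $\mc G^\circ/\mc U$ with $g^{-1}h\in\mc U\dot w_0\,\mc U$ form a principal homogeneous space for $\mc G^\circ$. Therefore
\[
\Gamma(\Delta_w)\otimes\kappa\cong R\Gamma_c\big(\mc G^\circ,\lambda^*(\nabla_{w_0w}\otimes\kappa)[N]\big),\qquad\lambda(g)=\dot w_0^{-1}g^{-1}\epsilon g .
\]
The map $\lambda$ is \'etale. The complex $(\nabla_v\otimes\kappa)[N]$ is the $*$-extension of a union of local systems on $\mc B\dot v\mc B$, shifted by $r+l(v)+N=\dim\mc B\dot v\mc B$. So it is a colimit of complexes in perverse degrees $\geq0$. As $\mc G^\circ$ is affine, Artin vanishing shows that $\Gamma(\Delta_w)\otimes\kappa$ lies in degrees $\geq0$.

By \eqref{eq:DL} and Poincar\'e duality, $\Gamma(\nabla_w)\otimes\kappa$ lies in degrees $\leq0$. Since $K\in\mc F(\Delta)\cap\mc F(\nabla)$, the complex $\Gamma(K)\otimes\kappa$ is concentrated in degree $0$.

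The stabilizers in $G^\circ$ of the points of $Y(w)$ are $p$-groups, so $R\Gamma_c(Y(w),\cO)$ is a perfect complex of $\cO G^\circ$-modules \cite[\S 3]{DeLu}. Hence $\Gamma(K)$ is perfect. As $\kappa G^\circ$ is self-injective, a minimal complex of projectives that represents $\Gamma(K)$ has only a term in degree $0$.
\end{proof}

\subsection{Morphisms between traces} \

The ring $R=\End(\one)$ acts on the morphisms in $\Mon$, by convolution from the left and from the right. A \emph{commutator} is a morphism $a*f-f*a$ with $a\in R$.

\begin{lem}\label{lem:flat}
Let $K\in\mc F(\Delta)$ and $K'\in\mc F(\nabla)$ have degree $\epsilon$. Then $\Hom(K^\flat,K'^\flat[i])$ is zero for $i\neq0$ and finitely generated over $\cO$ for $i=0$. The map $\Hom(K,K')\to\Hom(K^\flat,K'^\flat)$ is surjective, and its kernel is spanned by the commutators.
\end{lem}
\begin{proof}
The maps $(t,x)\mapsto tx$ and $(t,x)\mapsto xt$ become isomorphic when composed with the projection to $\mc Y$. This gives an isomorphism $(\one*K)^\flat\cong(K*\one)^\flat$, natural in both factors. So there is an automorphism $u$ of $K^\flat$, natural in $K$, with $u\circ(a*1_K)^\flat=(1_K*a)^\flat\circ u$. By naturality $u$ commutes with $(a*1_K)^\flat$. Hence $\flat$ kills the commutators.

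For $K=\Delta_v$ and $K'=\nabla_w$ the lemma follows from \eqref{eq:flat}, since $R/(a-w(a))=\cO[\mc T^w]$. In general we argue by induction on the filtrations. The groups $\Hom(K^\flat,K'^\flat)$ are exact in both variables, and the quotient of $\Hom(K,K')$ by the commutators is right exact in both variables.
\end{proof}

For $K,K'\in\Tilt$, let $\mc E(K,K')$ be the coend \eqref{eq:coend}. It is generated by the pairs of morphisms $f:K\to X*Y$ and $g:Y*X\to K'$ with $X,Y\in\Tilt$. The following theorem is an additive form, for the groups $\mc G$, of the trace computations in \cite{Ete1,Zhu,GRV}.

\begin{thm}\label{thm:trace}
If $K,K'\in\Tilt$ have degree $\epsilon$, then the map
\[
\mc E(K,K')\to\Hom_{\cO G}(\ch K,\ch K'),\qquad f\otimes g\mapsto\ch(g)\circ\tau_{X,Y}\circ\ch(f)
\]
is bijective.
\end{thm}
\begin{proof}
The source is a direct sum over the pairs of components $(C,C')$ that support $X$ and $Y$. A nonzero summand requires $CC'=\mc G^\circ\epsilon=C'C$. So $C$ meets $G$, and it determines $C'$. By Frobenius reciprocity, the target is the direct sum of the groups $\Hom_{\cO G^\circ}(\Gamma(K),\Gamma_C(K'))$ over the same $C$. The map respects these decompositions, so we fix $C$ and $C'$.

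\emph{Step 1: a base change formula.} Consider the subgroups
\[
\mc D_2=\mc B\times_{\mc T}\mc B\ \supset\ \mc D_1=\mc B\ \subset\ \mc D_0=\mc G^\circ
\]
of $\mc G^\circ\times\mc G^\circ$, the last two embedded diagonally. Let $\mc D_i\times\mc D_j$ act on $C\times C'$ by
\[
((b,b'),(d,d'))\cdot(x,y)=(dxb^{-1},b'yd'^{-1}),
\]
and let $\mc X_{ij}$ be the quotient stack. We get a diagram of four cartesian squares
\[
\begin{array}{ccccc}
\mc X_{22}&\leftarrow&\mc X_{12}&\to&\mc X_{02}\\
\uparrow&&\uparrow&&\uparrow\\
\mc X_{21}&\leftarrow&\mc X_{11}&\to&\mc X_{01}\\
\downarrow&&\downarrow&&\downarrow\\
\mc X_{20}&\leftarrow&\mc X_{10}&\to&\mc X_{00}.
\end{array}
\]
The arrows that point left or up are smooth, with fibre $\mc U$. We denote them by $\mu$. The others are proper, with fibre $\mc G^\circ/\mc B$. We denote them by $\nu$. The functors $\nu_*\mu^*$ along the four sides are
\[
D(\mc X_{22})\xrightarrow{m}D(\mc X_{02})\xrightarrow{t}D(\mc X_{00}),\qquad
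D(\mc X_{22})\xrightarrow{m'}D(\mc X_{20})\xrightarrow{t'}D(\mc X_{00}).
\]
Base change gives an isomorphism $\tau:tm\to t'm'$.

The right adjoints $m'^R$ and $t^R$ of the vertical functors have the form $\mu_*\nu^!$. The mate $mm'^R\to t^Rt'$ of $\tau$ is the composite of the mates for the four squares:
\[
\mu^*\mu_*\to\mu_*\mu^*,\qquad\mu^*\nu^!\to\nu^!\mu^*,\qquad\nu_*\mu_*\to\mu_*\nu_*,\qquad\nu_*\nu^!\to\nu^!\nu_* .
\]
The first two are isomorphisms because $\mu$ is smooth. The third is the composition isomorphism, and the fourth is base change for $!$-pullback. Hence $mm'^R\cong t^Rt'$.

The products $xy$ and $yx$ identify $\mc X_{02}$ and $\mc X_{20}$ with $\mc Y$. By Lang's theorem,
\[
\mc G^\circ\times C\to C\times C',\qquad(g,h)\mapsto(g^{-1}h,h^{-1}\epsilon g)
\]
is a $G^\circ$-torsor. It identifies $\mc X_{00}$ with the classifying stack of $G^\circ$. Under these identifications, the completions of $t(K^\flat)$ and $t'(K'^\flat)$ are $\Gamma(K)$ and $\Gamma_C(K')$. So with $\mc N=m'^R(K'^\flat)$ we obtain
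\begin{equation}\label{eq:BC}
\Hom(K^\flat,m\mc N)\cong\Hom_{\cO G^\circ}(\Gamma(K),\Gamma_C(K')).
\end{equation}
This bijection applies $t$, and then composes with $\tau_{\mc N}$ and with the image under $t'$ of the counit $m'\mc N\to K'^\flat$.

\emph{Step 2: tilting objects on $\mc X_{22}$.} For $X$ supported on $C$ and $Y$ supported on $C'$, let $\langle X,Y\rangle\in D(\mc X_{22})$ be the $!$-pushforward of $X\boxtimes Y$ along the natural $\mc T\times\mc T$-torsor. Then $m\langle X,Y\rangle=(X*Y)^\flat$ and $m'\langle X,Y\rangle=(Y*X)^\flat$. On this object $\tau$ induces $\tau_{X,Y}$, since both identify the two sides with the cohomology of the space of pairs $(g\,\mc U,h\,\mc U)$.

The stack $\mc X_{22}$ has one point for each pair of cells $(v,w)$, with automorphism group $\mc T^{vw}$ up to a connected unipotent group. As in \eqref{eq:flat}, $\langle\Delta_v,\Delta_w\rangle$ and $\langle\nabla_v,\nabla_w\rangle$ are the $!$- and $*$-extensions of $(\E\otimes\cO[\mc T^{vw}])[l(v)+l(w)]$. The ring $R$ surjects onto the endomorphisms of that object.

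Now let $X,Y\in\Tilt$ and $P=\langle X,Y\rangle$. Induction on the filtrations, as in Lemma \ref{lem:flat}, shows that $\Hom(P,P[i])=0$ for $i\neq0$ and that $\End(P)$ is finite over $\cO$. It also shows that
\begin{equation}\label{eq:onto}
\End(X)\otimes_{\cO}\End(Y)\to\End(P)\quad\text{is surjective.}
\end{equation}

\emph{Step 3: resolving $\mc N$.} Take $X$ and $Y$ so large that the thick subcategories they generate contain all $\Delta_v$ supported on $C$ and on $C'$, respectively. We claim that
\begin{equation}\label{eq:tensor}
\Hom(K^\flat,mP)\otimes_{\End(P)}\Hom(P,\mc N)\to\Hom(K^\flat,m\mc N)
\end{equation}
is bijective.

Call $\mc F\in D(\mc X_{22})$ \emph{good} if $\Hom(P,\mc F[i])$ is zero for $i\neq0$ and finite over $\cO$ for $i=0$. The object $P$ is good by Step 2, and $\mc N$ is good by adjunction and Lemma \ref{lem:flat}. For good $\mc F$, choose $P^d\to\mc F$ that is surjective on $\Hom(P,-)$. Its fibre is again good. So there are distinguished triangles
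\[
\mc N_{i+1}\to P^{d_i}\to\mc N_i\qquad(i\geq0),
\]
with $\mc N_0=\mc N$ and all $\mc N_i$ good.

Up to a shift, $R\Hom(\langle\Delta_v,\Delta_w\rangle,\mc F)$ is the completed $!$-restriction of $\mc F$ to the stratum $(v,w)$. Each $\langle\Delta_v,\Delta_w\rangle$ lies in the thick subcategory generated by $P$. Hence all good objects have their cohomology in one bounded range of degrees, and the same holds for the $m\mc N_i$. By \eqref{eq:flat}, $R\Hom(K^\flat,-)$ has finite cohomological amplitude. So there is a $j_0$ with $\Hom(K^\flat,m\mc N_i[j])=0$ for all $i$ and all $j\geq j_0$.

By Lemma \ref{lem:flat}, $\Hom(K^\flat,mP[j])=0$ for $j>0$. Therefore
\[
\Hom(K^\flat,m\mc N_i[j])\cong\Hom(K^\flat,m\mc N_{i+1}[j+1])\qquad\text{for }j\geq1,
\]
and all these groups vanish. It follows that both $\Hom(K^\flat,m(-))$ and $\Hom(P,-)$ turn $P^{d_1}\to P^{d_0}\to\mc N\to0$ into an exact sequence. The map \eqref{eq:tensor} is bijective with $P$ in place of $\mc N$, so the claim follows.

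\emph{Step 4: conclusion.} By \eqref{eq:BC} and \eqref{eq:tensor}, the map $f\otimes g\mapsto t'(g)\circ\tau_P\circ t(f)$ is a bijection
\[
\Hom(K^\flat,(X*Y)^\flat)\otimes_{\End(P)}\Hom((Y*X)^\flat,K'^\flat)\to\Hom_{\cO G^\circ}(\Gamma(K),\Gamma_C(K')).
\]
With Lemma \ref{lem:flat}, this proves surjectivity in the theorem.

Any element of our summand of $\mc E(K,K')$ is represented with a single pair $X,Y$, which we may enlarge as in Step 3. Suppose that it maps to zero. By Lemma \ref{lem:flat} and \eqref{eq:onto}, it is a sum of defining relations of the coend and of terms $f\otimes g$ in which $f$ or $g$ is a commutator. Those terms vanish in the coend too. Indeed, for $a\in R$,
\[
(a*f)\otimes g=f\otimes g\circ(1_Y*a*1_X)=(f*a)\otimes g,
\]
where we move $a$ first as an endomorphism of $X$ and then as an endomorphism of $Y$. The argument for $g$ is the same.
\end{proof}

\section{The Jordan decomposition}

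\subsection{The Morita equivalence} \

We return to $s$, $(\chi,\sigma)$ and $\mc H$ from Paragraph \ref{par:endo}. By Proposition \ref{prop:endo} we can identify $\SB(\mc G)_\chi$ and $\SB(\mc H)_\chi$ with one rigid monoidal category $\SB_\chi$. Theorem \ref{thm:soergel}, for $\mc G$ and for $\mc H$, equips it with two trace functors
\[
\ch_G:\SB_\chi\to\cO G\text{-Mod},\qquad\ch_H:\SB_\chi\to\cO H\text{-Mod}.
\]
Let $\SB_{\chi,\sigma}$ be the class of objects of degree $\sigma$ for the $A_\chi$-grading. For the $A$-grading they have degree $\epsilon$.

Let $K\in\SB_{\chi,\sigma}$, regarded as a tilting sheaf on $\mc G$. Its restriction to each cell is a finite sum of copies of $\mc L_we_\chi[l(w)]$. So the Bruhat stratification filters $K$ functorially by objects $\Delta_we_\chi$, say with multiplicities $m_w(K)$. The functor $\V$ turns this into a filtration by bimodules $Q_we_\chi$.

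Over the fraction field of $Re_\chi$, these bimodules become simple and pairwise non-isomorphic, as graded bimodules. So the $m_w(K)$ depend only on the bimodule. In particular they are the same for $\mc G$ and for $\mc H$, and they vanish unless $w\in W_\chi\sigma$. Applying this to $B_{\beta_1}\otimes\cdots\otimes B_{\beta_d}\otimes Q_\sigma e_\chi$ for reduced words in $W_\chi$, we see by unitriangularity that
\begin{equation}\label{eq:span}
\text{the vectors }(m_w(K))_w\text{ span }\Z^{W_\chi\sigma}.
\end{equation}
Let $\theta:Re_\chi\to\overline\K$ be a homomorphism of $\cO$-algebras. By \eqref{eq:DL}, the generalized $\theta$-eigenspace of $R$ in $\Gamma(K)\otimes\overline\K$ has the character
\begin{equation}\label{eq:char}
\sum\nolimits_{w\in W_\chi\sigma,\ w\theta=\theta}m_w(K)\,(-1)^{l(w)}R_w(\theta).
\end{equation}

\begin{lem}\label{lem:gen}
The modules $\ch_G(K)$ with $K\in\SB_{\chi,\sigma}$ are finitely generated projective objects of $\Rep_s(G)$, and they generate it. The same holds for $\ch_H$ and $\Rep_\chi(H)$.
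\end{lem}
\begin{proof}
By Proposition \ref{prop:proj} and \eqref{eq:char}, $\Gamma(K)$ is a projective $\cO G^\circ e_s$-module. Let $\rho_w$ be the sum of the $R_w(\theta)$ with $\theta_{\ell'}=\chi$. By \eqref{eq:span} and \eqref{eq:char}, every $\rho_w$ with $w\in W_\chi\sigma$ is an integral combination of the characters of the $\Gamma(K)$.

The regular character of $G^\circ$ is $|W|^{-1}\sum_{w,\theta}R_w(\theta)(1)\,R_w(\theta)$ \cite[Proposition 7.5]{DeLu}, and $R_w(\theta)(1)$ does not depend on $\theta$. Every parameter for $s$ is $W$-conjugate to a pair $(\chi,w)$ with $w\in W_\chi\sigma$. So the character of $\cO G^\circ e_s$ is a rational combination of these $\rho_w$, and hence of the characters of the $\Gamma(K)$.

The characters of the indecomposable projective modules are linearly independent. Therefore each indecomposable projective $\cO G^\circ e_s$-module is a summand of some $\Gamma(K)$. Now induce to $G$, and use $\cO Ge_s\cO G=\cO Ge_s^G$. The argument applies equally to $\mc H$.
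\end{proof}

\begin{thm}\label{thm:main}
Suppose that $\mc G$ satisfies Condition \ref{cond}. There is an $\cO$-linear equivalence
\[
J:\Rep_s(G)\to\Rep_\chi(H),
\]
together with isomorphisms $J\ch_G(K)\cong\ch_H(K)$ for $K\in\SB_{\chi,\sigma}$. These isomorphisms are compatible with the morphisms in $\SB_{\chi,\sigma}$, and with the $\tau_{X,Y}$ for which $X*Y$ and $Y*X$ lie in $\SB_{\chi,\sigma}$.

This structure determines $J$ up to a unique isomorphism. The functor $J$ carries the action of $\epsilon$ to the action of $\sigma$, and it restricts to an equivalence $\Rep_s(\bar G)\to\Rep_\chi(\bar H)$.
\end{thm}
\begin{proof}
Let $K,K'\in\SB_{\chi,\sigma}$. In the coend $\mc E(K,K')$ over $\SB(\mc G)$, decompose $X$ and $Y$ by means of the idempotents of $R$ on both sides. A nonzero map $K\to X*Y$ forces the left idempotent of $X$ and the right idempotent of $Y$ to be $e_\chi$. A nonzero map $Y*X\to K'$ forces the other two to be $e_\chi$. So this coend equals the coend over $\SB_\chi$. The same is true for the coend over $\SB(\mc H)$.

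By Theorem \ref{thm:trace}, both $\ch_G$ and $\ch_H$ are therefore universal on $\SB_{\chi,\sigma}$, in the sense of Appendix \ref{sec:A}. Lemma \ref{lem:A} gives a unique isomorphism, with the stated compatibilities, between the full subcategories on the $\ch_G(K)$ and on the $\ch_H(K)$. By Lemma \ref{lem:gen} these are additive categories of finitely generated projective generators. So the isomorphism extends to an equivalence $J$, uniquely up to a unique isomorphism.

By \eqref{eq:tau} and Lemma \ref{lem:A}, the endomorphism $\tau_{K,\one}$ is the action of $\epsilon$ on $\ch_G(K)$, and it is the action of $\sigma$ on $\ch_H(K)$. So $J$ matches these two central elements on generators, and hence on all objects.
\end{proof}

The construction uses only the data in Condition \ref{cond}, the pinnings, $(\chi,\sigma)$ and $\psi$. So $J$ is compatible with isomorphisms of these data. That includes automorphisms of $\cO$, which replace $\chi$ and $\psi$ by their conjugates.

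\subsection{Compatibility with induction} \

Let $I\subset\Pi$, and let $A'\subset A$ be a subgroup that contains $Z$ and $\epsilon$ and stabilizes $I$. Let $\mc P^\circ\supset\mc M^\circ$ be the standard parabolic and Levi subgroups for $I$. Put $\mc P=\mc P^\circ A'$ and $\mc M=\mc M^\circ A'$. Then $(\mc M,A',\epsilon)$ satisfies Condition \ref{cond}. With $P=Z_{\mc P}(\epsilon)$ and $M=Z_{\mc M}(\epsilon)$, Harish-Chandra induction $R_M^G$ is inflation to $P$ followed by $\ind_P^G$. For $I=\Pi$ it is ordinary induction.

Suppose that $\sigma\in W_I\epsilon$, so that $(\chi,\sigma)$ is also a parameter for $\mc M$. The roots $\Phi_\chi\cap\Z I$ form a standard parabolic subsystem of $\Phi_\chi$. The group $W_I\rtimes A'$ preserves $\Phi^+\setminus\Z I$, so $A'_\chi=A_\chi\cap(W_I\rtimes A')$. Hence the endoscopic group $\mc H_M$ of $\mc M$ is a subgroup of $\mc H$ of the kind just described. Let $J_M$ be the equivalence of Theorem \ref{thm:main} for $\mc M$.

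\begin{thm}\label{thm:ind}
\enuma{
\item There is a canonical isomorphism of functors $J\circ R_M^G\cong R_{H_M}^H\circ J_M$.
\item Let $w\in W_\chi\sigma$, and let $\theta$ be a character of $\mc T^w$ with $\ell'$-part $\chi$. In the Grothendieck groups of finitely generated projective modules over $\overline\K G$ and $\overline\K H$, the functor $J$ sends
\[
(-1)^{l(w)}\,\ind_{G^\circ}^GR_w^{G^\circ}(\theta)\qquad\text{to}\qquad(-1)^{l_{\mc H}(w)}\,\ind_{H^\circ}^HR_w^{H^\circ}(\theta),
\]
where $l_{\mc H}$ is the length function for $\mc H$.
}
\end{thm}
\begin{proof}
(a) Put $\mc U_M=\mc U\cap\mc M$. As $\mc P/\mc U=\mc M/\mc U_M$, extension by zero from $\mc P$ is a monoidal functor $\iota:\Tilt(\mc M)\to\Tilt(\mc G)$. Restriction from $\mc G/\mc U$ to $\mc M/\mc U_M$ sends $\Xi$ to its version for $\mc M$. It commutes with translation by $A'$ and with convolution by $\iota(X)$. Morphisms of Whittaker sheaves are computed on $\mc TA$, so this restriction gives a monoidal isomorphism $\V_{\mc G}\circ\iota\cong\V_{\mc M}$. Thus $\iota$ corresponds to the inclusion $\SB(\mc M)\subset\SB(\mc G)$.

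Let $K\in\Tilt(\mc M)$ have degree $\epsilon$. By Lang's theorem for $\mc P^\circ$, we have $g^{-1}\epsilon g\in\mc P^\circ\epsilon$ if and only if $g\in G\mc P^\circ$. So $c^*\iota(K)$ is supported on
\[
G\mc P^\circ/\mc U=G\times^P(M\mc M^\circ/\mc U_M).
\]
This gives a natural isomorphism $\ch_G(\iota K)\cong R_M^G\ch_M(K)$. The same description of the space of pairs $(g\,\mc U,h\,\mc U)$ shows that it commutes with $\tau_{X,Y}$, whenever $X*Y$ and $Y*X$ have degree $\epsilon$. All this holds for $\mc H_M\subset\mc H$ as well. For $K\in\SB(\mc M)_{\chi,\sigma}$ we obtain
\[
JR_M^G\ch_M(K)\cong\ch_H(K)\cong R_{H_M}^HJ_M\ch_M(K),
\]
compatibly with the maps $\ch_M(f)$ and $\tau_{X,Y}$. By Theorem \ref{thm:trace}, composites of these maps span all morphisms between the projective generators $\ch_M(K)$. Both functors are right exact and commute with direct sums, so the isomorphism extends uniquely to all objects.

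(b) The isomorphisms $J\ch_G(K)\cong\ch_H(K)$ commute with the action of $R$, so they match the generalized $\theta$-eigenspaces. Apply \eqref{eq:char} for $\mc G$ and for $\mc H$, and use \eqref{eq:span} to isolate the term $w$.
\end{proof}

\subsection{Special cases} \

\begin{cor}\label{cor:cases}
The three statements of Theorem \ref{thm:C} hold. In part \textup{(b)} we have $\Omega=Z_{A_\chi}(\sigma)$, and the equivalence passes to the quotients by $\epsilon$ and by $\sigma$.
\end{cor}
\begin{proof}
(a) Take $\mc G$ as in Example \ref{ex:groups}.a. The projection $\mc G\to\langle\epsilon\rangle\cong\Z$ induces a homomorphism $\mc H\to\Z$ that sends $\sigma$ to $1$. Its kernel acts on $\mc H^\circ$ by algebraic automorphisms. The $\sigma$-stable components of this kernel form a smooth group scheme $\mathbf H$ with neutral component $\mc H^\circ$, for which $\sigma$ is a Frobenius map over $\F_q$. Then $\bar H=\mathbf H(\F_q)$, and Theorem \ref{thm:main} applies.

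(b) Here $Z=1$, so \eqref{eq:H} gives $\mc H=\mc H^\circ\rtimes A_\chi$ and $H=H^\circ\rtimes\Omega$. The $\Omega$-invariant character $\hat\chi$ extends to $H$, trivially on $\Omega$. Tensoring with this extension identifies $\Rep_\chi(H)$ with the category of modules over the unipotent blocks of $H^\circ$. It does not change the action of $\sigma\in\Omega$.

(c) By Example \ref{ex:groups}.b, the finite group is of the form $\bar G$. Each of its blocks is a direct factor of some $\cO\bar Ge_s^G$, and a Morita equivalence matches blocks.
\end{proof}

\appendix

\section{Trace functors on rigid categories}\label{sec:A}

Let $\mc C$ be an additive, $\cO$-linear, rigid monoidal category. We write its product by juxtaposition and suppress the associativity and unit constraints. A \emph{trace functor} is an $\cO$-linear functor $t$ on $\mc C$, with natural isomorphisms $\tau_{X,Y}:t(XY)\to t(YX)$ such that
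\begin{equation}\label{eq:cocycle}
\tau_{XX',Y}=\tau_{X',YX}\circ\tau_{X,X'Y}.
\end{equation}
For $K,K'\in\mc C$ we form the coend
\begin{equation}\label{eq:coend}
\mc E(K,K')=\Big(\bigoplus\nolimits_{X,Y}\Hom(K,XY)\otimes_{\cO}\Hom(YX,K')\Big)\Big/\sim .
\end{equation}
The relations are $(uv)\circ f\otimes g\sim f\otimes g\circ(vu)$, for morphisms $u:X\to X'$ and $v:Y\to Y'$. By the naturality of $\tau$, the formula $[f,g]_t=t(g)\circ\tau_{X,Y}\circ t(f)$ defines a map
\[
\mc E(K,K')\to\Hom(tK,tK').
\]
We call $t$ \emph{universal} on a class $\mc K$ of objects if this map is bijective for all $K,K'\in\mc K$.

\begin{lem}\label{lem:A}
\enuma{
\item Every trace functor satisfies $\tau_{\one,Y}=\mr{id}$.
\item Let $t_1$ and $t_2$ be universal on $\mc K$. Then $t_1K\mapsto t_2K$ and $[f,g]_{t_1}\mapsto[f,g]_{t_2}$ define an isomorphism between the full subcategories indexed by $\mc K$. It is the unique one that matches the morphisms $t_i(f)$ and the $\tau_{X,Y}$, provided that the coends are generated by the $X,Y$ with $XY,YX\in\mc K$.
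}
\end{lem}
\begin{proof}
(a) By \eqref{eq:cocycle} with $X=X'=\one$, the isomorphism $\tau_{\one,Y}$ is idempotent.

(b) The assignment is well defined and bijective on morphisms, by universality. To see that it respects composition, we give a formula for composition that is valid for every trace functor $t$. Consider
\[
f:K\to XY,\qquad g:YX\to K',\qquad f':K'\to X'Y',\qquad g':Y'X'\to K''.
\]
Let $X^*$ be a dual of $X'$, with coevaluation $\eta:\one\to X'X^*$. By duality there is a unique $h:X^*YX\to Y'$ with $f'\circ g=(1_{X'}h)\circ(\eta1_{YX})$. Naturality and \eqref{eq:cocycle} give
\begin{align*}
\tau_{X',Y'}\circ t(f'\circ g)\circ\tau_{X,Y}
&=t(h1_{X'})\circ\tau_{X',X^*YX}\circ\tau_{X,X'X^*Y}\circ t(1_X\eta1_Y)\\
&=t(h1_{X'})\circ\tau_{XX',X^*Y}\circ t(1_X\eta1_Y).
\end{align*}
Hence
\[
[f',g']_t\circ[f,g]_t=\big[(1_X\eta1_Y)\circ f,\ g'\circ(h1_{X'})\big]_t ,
\]
and the pair on the right does not depend on $t$.

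By (a), each $t(f)$ is of the form $[1,f]_t$ with $X=\one$. Each $\tau_{X,Y}$ equals $[1,1]_t$. So these morphisms, and in particular the identities, are matched. Under the stated proviso their composites span all morphisms, which gives uniqueness.
\end{proof}

The proviso holds for $\mc K=\SB_{\chi,\sigma}$. Indeed, we may take $X$ and $Y$ homogeneous for the $A_\chi/Z$-grading, and then a nonzero contribution requires that both products have degree $\sigma$.

\end{document}
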